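\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Infinitely many non-Haken covers]{A closed hyperbolic 3-manifold with infinitely many non-Haken covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Agol proved that there are non-Haken 3-manifolds of arbitrarily large Heegaard genus. We show that they can all be taken to be finite covers of one explicit closed hyperbolic 3-manifold. This manifold also has an infinite tower of non-Haken covers. In particular, there are non-Haken hyperbolic 3-manifolds of arbitrarily large genus, rank and volume whose injectivity radii are bounded below.
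\end{abstract}

\maketitle

\section{Introduction}

All 3-manifolds in this paper are orientable. A closed irreducible 3-manifold is \emph{Haken} if it contains a two-sided embedded incompressible surface of positive genus. Otherwise it is \emph{non-Haken}, or \emph{small}.

\subsection*{Previous results}
Answering a question of Reid, Agol \cite{A1} constructed small links with arbitrarily many components. He deduced that there are closed non-Haken 3-manifolds of arbitrarily large Heegaard genus. The strongest refinements we know are the following.
\begin{itemize}
\item Li \cite{Li} constructed, for every $g\ge2$, closed non-Haken hyperbolic 3-manifolds with a genus $g$ Heegaard splitting of arbitrarily large distance.
\item Worden \cite{W} constructed small knots in $S^3$ whose exteriors have any prescribed Heegaard genus $g\ge4$. Dehn filling gives closed non-Haken manifolds of genus exactly $g$.
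\end{itemize}
In all three papers the filling slopes are chosen separately for each link, using Hatcher's theorem on boundary slopes \cite{Ha}. They obtain no covering relations among the examples and no lower bound on injectivity radius.

Every closed hyperbolic 3-manifold has a Haken finite cover \cite{A2}, and it is natural to ask whether all but finitely many of its finite covers are Haken. Infinite towers of hyperbolic rational homology spheres are known \cite{BBW,CD,BE}. Being a rational homology sphere is weaker than being non-Haken, and the manifolds in the main tower of \cite{CD} are in fact Haken. In the cusped case, the cyclic covers of a hyperbolic once-punctured torus bundle contain no closed essential surface \cite{FH,CJR}. However, only finitely many of these covers extend over any given non-Haken Dehn filling.

\subsection*{The new result}
We prove that Agol's theorem holds among the covers of a single closed hyperbolic manifold. Let $\Lambda$ be the orientation-preserving Euclidean $(3,3,3)$ triangle group. For each positive even integer $n$ not divisible by $3$, Section~\ref{s:con} defines a closed 3-manifold $M(n)$ and an epimorphism $\rho\colon\pi_1M(n)\to\Lambda$.

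\begin{theorem}\label{main}
Let $n\ge 200000$ be even and not divisible by $3$. Then $M=M(n)$ is hyperbolic. For a finite-index subgroup $\Gamma\le\Lambda$, the cover $M_\Gamma$ corresponding to $\rho^{-1}(\Gamma)$ is non-Haken if and only if $\Gamma$ contains a nontrivial rotation. Moreover:
\begin{enumerate}
\item[(a)] For every $k\ge1$, $M$ has a non-Haken cover $M_k$ of degree $k^2$ with
\[
\operatorname{genus}(M_k)\ \ge\ \operatorname{rank}\pi_1M_k\ \ge\ \dim H_1(M_k;\F_2)\ \ge\ k-1 .
\]
\item[(b)] There is an infinite tower $M=N_0\leftarrow N_1\leftarrow N_2\leftarrow\cdots$ of non-Haken manifolds in which each map is a regular $3$-fold covering.
\item[(c)] As $n$ varies, the manifolds $M(n)$ represent infinitely many commensurability classes.
\end{enumerate}
\end{theorem}

Injectivity radius does not decrease in covers, so (a) gives:

\begin{corollary}\label{cor}
There is an $\epsilon>0$ for which there exist closed non-Haken hyperbolic 3-manifolds of injectivity radius at least $\epsilon$ and arbitrarily large Heegaard genus, rank and volume.
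\end{corollary}

To our knowledge, no commensurability class of closed hyperbolic 3-manifolds was previously known to contain infinitely many non-Haken manifolds. We also know of no earlier infinite family of closed non-Haken hyperbolic manifolds with injectivity radius bounded below.

By a theorem of Maher \cite[Theorem 1.1]{Ma}, the genus must be unbounded in any infinite family of non-Haken covers of a closed hyperbolic 3-manifold. All our covering subgroups contain $\ker\rho$, so the towers are not cofinal. We do not decide whether large injectivity radius forces a manifold to be Haken.

\subsection*{Method}
The manifold $M$ is a double branched cover of a Seifert fibred space over $S^2(3,3,3)$, so $M_\Gamma$ maps to a Euclidean 2-orbifold. The main step is a positivity inequality for translation lengths, with constants independent of $\Gamma$. It shows that, in every action of $\pi_1M_\Gamma$ on a tree, the fundamental groups of the fibres of this map have fixed points. The action is then described by curves in the base orbifold, and $S^2(3,3,3)$ has no essential simple closed curve.

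The idea of twisting along the boundary curves of a system of pairs of pants comes from \cite{A1}, and its use in double branched covers comes from \cite{Li}. Describing a 3-manifold by a map to a surface is in the spirit of Costantino and Thurston \cite{CT}. Our inequality is a quantitative form of the cancellation underlying Hatcher's theorem \cite{Ha}, and it replaces that theorem in the argument. We do not use the results of these four papers. The standard results we do use are stated where they are needed.

\section{The construction}\label{s:con}

\subsection{The plane}
Let $\omega=e^{2\pi i/3}$ and $E=\Z[\omega]$. For $0\ne\alpha\in E$ put
\[
\Lambda_\alpha=\{\,z\mapsto\omega^jz+\lambda \;:\; j\in\Z,\ \lambda\in\alpha(1-\omega)E\,\},\qquad \Lambda=\Lambda_1 .
\]
Then $[\Lambda:\Lambda_\alpha]=|\alpha|^2$. The points of $\C$ with nontrivial stabilizer in $\Lambda$ are exactly the points of $E$. The oriented orbifold $\Sigma=\C/\Lambda$ is the double of one equilateral triangle of the lattice $E$, so it is $S^2(3,3,3)$.

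Suppose a finite-index subgroup $\Gamma\le\Lambda$ contains a nontrivial rotation. Then $\C/\Gamma$ is a closed orientable Euclidean 2-orbifold with at least one cone point, and all its cone points have order $3$. Hence $\C/\Gamma$ is again $S^2(3,3,3)$.

In each triangle of the lattice $E$, join the midpoints of the sides. These segments fit together into three families of parallel \emph{lines}: the lines
\[
\operatorname{Im}z=\tfrac{\sqrt3}{2}\bigl(j+\tfrac12\bigr),\qquad j\in\Z,
\]
and their images under multiplication by $\omega$ and $\omega^2$. They form the trihexagonal (kagome) tiling, whose faces are triangles and hexagons. The hexagons are centred at the points of $E$. Each edge separates a triangle from a hexagon. At each vertex two lines cross, and on each side of either line there is one triangle and one hexagon at that vertex.

The image $D\subset\Sigma$ of the lines is the standard three-crossing projection of the trefoil. It has two triangular faces and three bigon faces, and each bigon contains one cone point.

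\subsection{The manifolds}
Choose a small open disc $\Delta_i$ in each of the five faces of $D$, centred at the cone point if the face is a bigon. Let $R=\Sigma\setminus\bigcup_i\Delta_i$ and $S^1=\R/\Z$. On the boundary of $R\times S^1$, let $s_i=\partial\Delta_i\times\{0\}$, oriented as the boundary of $\Delta_i$, and let $c$ denote the oriented $S^1$ factor.

Let $n>0$ be even and not divisible by $3$. Dehn fill $R\times S^1$ along the slopes
\begin{equation}\label{slopes}
s_i-nc\quad\text{(triangles)},\qquad 3s_i-nc\quad\text{(bigons)} .
\end{equation}
The result is a Seifert fibred space $Y$ with base orbifold $\Sigma$.

Let $L\subset R\times[-\frac14,\frac14]$ be a smooth alternating trefoil with regular projection $D$. Take the three bigons, remove their discs $\Delta_i$, and join them by half-twisted bands at the crossings. This gives a checkerboard surface in $R\times[-\frac14,\frac14]$, bounded by $L$ and three of the curves $s_i$. Intersection with this surface defines
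\[
\chi\colon H_1\bigl((R\times S^1)\setminus L\bigr)\to\Z/2 .
\]
The value of $\chi$ is $1$ on a meridian of $L$ and on the fibres over the bigons. It is $0$ on the fibres over the triangles. It is also $0$ on each $s_i$, which can be pushed to height $\frac12$. Since $n$ is even, $\chi$ vanishes on the slopes \eqref{slopes}, so it extends to $Y\setminus L$.

Define $M=M(n)$ to be the double cover of $Y$ branched along $L$ that is determined by $\chi$.

Let $\wh Y\to Y$ be the regular cover with deck group $\Lambda=\pi_1^{\rm orb}(\Sigma)$. It is an oriented circle bundle $p\colon\wh Y\to\C$. The preimage $\wh L$ of $L$ has exactly one component over each line, and this component projects diffeomorphically to the line.

Let $\wh M\to\wh Y$ be the pullback of $M\to Y$. It is a double cover with nonempty branch set, so $\wh M$ is connected. We identify $\wh L$ with its preimage in $\wh M$. The group $\Lambda$ acts freely on $\wh M$ with quotient $M$, and this defines $\rho$. Write
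\[
q\colon\wh M\to\C
\]
for the $\Lambda$-equivariant projection. For a finite-index subgroup $\Gamma\le\Lambda$ put $M_\Gamma=\wh M/\Gamma$ and $G_\Gamma=\pi_1M_\Gamma$. With $K=\pi_1\wh M$ we have an exact sequence
\[
1\to K\to G_\Gamma\to\Gamma\to1 .
\]
Let $\wt M$ be the universal cover, and let $\wt q\colon\wt M\to\C$ be the map induced by $q$.

\begin{lemma}\label{free}
The group $K$ is free, and every $M_\Gamma$ is irreducible.
\end{lemma}

\begin{proof}
Let $A_0=(1-\omega)E$ be the translation subgroup of $\Lambda$. Choose an $\R$-linear map $\xi\colon\C\to\R$ with $\xi(A_0)=\Z$ whose kernel is parallel to none of the lines. Then $\xi\circ q$ descends to a map $M_{A_0}\to\R/\Z$.

This map is a submersion. Indeed, $q$ is a submersion away from $\wh L$, and $\xi\circ q$ has nonzero derivative along $\wh L$. So $M_{A_0}$ fibres over the circle. The fibre $S$ is a closed surface, and it is connected because $\xi(A_0)=\Z$. We have $K\le\pi_1S$ and
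\[
\pi_1S/K\cong A_0\cap\ker\xi\cong\Z .
\]
Thus $K$ is the fundamental group of a noncompact surface, so it is free. Also $S$ is not a sphere, so $\wt M\cong\R^3$, and every $M_\Gamma$ is irreducible.
\end{proof}

\subsection{The fibres of $q$}\label{s:fib}
We orient all arcs and loops in fibres of $q$ by lifting the orientation of the fibres of $p$. Paths are concatenated from left to right.

\smallskip\noindent\emph{Over a vertex.}
Let $v$ be a vertex of the tiling. The circle $p^{-1}(v)$ meets $\wh L$ in a lower point $z_-$ and an upper point $z_+$. These cut it into a \emph{short arc} from $z_-$ to $z_+$, with heights in $[-\frac14,\frac14]$, and a long arc from $z_+$ to $z_-$. So $\Theta_v=q^{-1}(v)$ is a graph with two edges $e_1,e_2$ from $z_-$ to $z_+$ and two edges $f_1,f_2$ from $z_+$ to $z_-$. We call these \emph{vertical edges}.

\smallskip\noindent\emph{Over an edge.}
Over an edge $\varepsilon$ of the tiling lies one arc of $\wh L$, which we call a \emph{branch edge}. For $\zeta\in\varepsilon$, regard $p^{-1}(\zeta)$ as a loop based on this arc. These loops sweep out a square whose interior misses $\wh L$. So the family has exactly two continuous lifts to $\wh M$. We denote them by $a_\zeta$ and $b_\zeta$ and call them the \emph{petals}.

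The petals are loops based on the branch edge. If $\zeta$ is interior to $\varepsilon$, then $q^{-1}(\zeta)$ is the figure eight $a_\zeta\cup b_\zeta$. At an endpoint $v$ of $\varepsilon$, each petal is a path of two vertical edges of $\Theta_v$.

\smallskip\noindent\emph{Over a face.}
For a closed face $\phi$, the solid torus $p^{-1}(\phi)$ has interior disjoint from $\wh L$. The values of $\chi$ determine how it lifts. If $\phi$ is a triangle, it has two lifts to $\wh M$. If $\phi$ is a hexagon, its connected double cover maps onto $q^{-1}(\phi)$. We call the resulting maps $W\cong\phi\times S^1\to\wh M$ \emph{tubes}. They are embeddings on their interiors. There are two tubes over each triangle and one over each hexagon.

The tubes over $\phi$ together cover $q^{-1}(\phi)$. Hence three tubes meet along each edge $\varepsilon$, and their fibres over $\zeta\in\varepsilon$ are
\begin{equation}\label{petals}
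a_\zeta,\quad b_\zeta\quad\text{(the two triangle tubes)},\qquad a_\zeta b_\zeta\quad\text{(the hexagon tube)}.
\end{equation}
The last loop becomes $b_\zeta a_\zeta$ if one starts at its other visit to the branch edge.

\begin{lemma}\label{six}
The fibres over a vertex $v$ of the six tubes at $v$ are, up to starting point, the loops
\[
e_1f_1,\quad e_2f_2,\quad e_1f_1e_2f_2,\qquad e_1f_2,\quad e_2f_1,\quad e_1f_2e_2f_1 .
\]
\end{lemma}

\begin{proof}
Fix a face at $v$. The fibres over $v$ of its tubes together traverse each edge of $\Theta_v$ once. At $z_+$ they therefore determine a bijection $\{e_1,e_2\}\to\{f_1,f_2\}$.

This bijection is found by pushing the fibre of $p$ slightly into the face and lifting it near $z_+$. So it depends only on which side of the upper strand the face lies. The two sides give different bijections, because the two push-offs differ by a meridian of $\wh L$.

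Each side contains one triangle, which gives two loops of length two, and one hexagon, which gives one loop of length four. The bijection $e_i\mapsto f_i$ gives the first three loops in the list. The other bijection gives the last three.
\end{proof}

Put $n_W=n$ if $W$ is a tube over a triangle, and $n_W=n/2$ if $W$ is a tube over a hexagon.

\begin{lemma}\label{loop}
Let $W$ be a tube over a face $\phi$ with $k$ sides. There is a loop $s_W$ in $W$ which projects once counterclockwise around $\partial\phi$, consists alternately of $k$ branch edges and $k$ vertical edges, and is homotopic in $W$ to the $n_W$-th power of the oriented fibre of $W$.
\end{lemma}

\begin{proof}
In $p^{-1}(\phi)$, follow $\wh L$ counterclockwise over each side of $\phi$, and use the short arc to change strands at each corner. This loop has heights in $[-\frac14,\frac14]$. It is therefore homotopic in $p^{-1}(\phi)$ to a lift of $s_i$ if $\phi$ is a triangle, and to a lift of $s_i^3$ if $\phi$ is a hexagon. By \eqref{slopes}, it is homotopic to $c^n$ in both cases.

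Now lift this loop to $W$. In the hexagon case the fibre of $W$ covers $c$ twice, and the lift closes up because $n$ is even.
\end{proof}

\section{Two lemmas about trees}

Let $T$ be a simplicial tree with edges of length one and metric $d$. All group actions on $T$ are simplicial and without inversions. In particular, a subgroup that fixes a point fixes a vertex. In this section, all automorphisms belong to a group acting in this way.

Write $|g|_x=d(x,gx)$, so that $|gh|_x\le|g|_x+|h|_x$ and $|g^{-1}|_x=|g|_x$. Let $\ell(g)=\min_x|g|_x$, and let $C_g$ be the subtree on which the minimum is attained. It is the fixed set of $g$ if $\ell(g)=0$, and the axis of $g$ otherwise. We use two standard facts; see \cite[\S1]{CM} and \cite[I.6]{Se}.
\begin{enumerate}
\item[(T1)] The segment $[x,gx]$ meets $C_g$, and $|g|_x=\ell(g)+2d(x,C_g)$. In particular, $x\mapsto|g|_x$ is convex along segments.
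\item[(T2)] If $C_g\cap C_h=\emptyset$, then $\ell(gh)=\ell(g)+\ell(h)+2d(C_g,C_h)$.
\end{enumerate}
Taking a point of $C_g$ nearest to $C_h$ gives a quantitative form of Serre's lemma.
\begin{enumerate}
\item[(T3)] If $\ell(g),\ell(h),\ell(gh)\le m$, then some $x\in C_g$ has $|g|_x\le m$ and $|h|_x\le m$.
\end{enumerate}

\begin{lemma}\label{vertex}
Suppose that each of
\[
a,\quad b,\quad ab,\quad t,\quad abt^{-1},\quad atbt^{-1}
\]
has translation length at most $m$. Then there is an $x\in T$ with $|a|_x\le3m$, $|b|_x\le3m$ and $|t|_x\le m$.
\end{lemma}

\begin{proof}
Apply (T3) to the pairs $(a,b)$, $(t^{-1},ab)$ and $(a,tbt^{-1})$. We obtain points $x_1,x_2,x_3$, with $x_2\in C_t$, such that each of
\[
|a|_{x_1},\quad |b|_{x_1},\quad |ab|_{x_2},\quad |a|_{x_3},\quad |tbt^{-1}|_{x_3}
\]
is at most $m$. Put $x_4=t^{-1}x_3$, so that $|b|_{x_4}\le m$.

Let $x$ be the point of $C_t$ nearest to $x_1$. Then $|t|_x\le m$, and $x$ lies on every segment that starts at $x_1$ and meets $C_t$. In particular $x\in[x_1,x_2]$, so $|ab|_x\le2m$ by convexity.

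The segment $[x_4,x_3]=[x_4,tx_4]$ meets $C_t$ and is contained in $[x_1,x_3]\cup[x_1,x_4]$. Hence $x\in[x_1,x_3]$ or $x\in[x_1,x_4]$. By convexity, $|a|_x\le m$ or $|b|_x\le m$. Since $|ab|_x\le2m$, both are at most $3m$.
\end{proof}

If $\ell(g)>0$, identify $C_g$ isometrically with $\R$ so that $g$ translates in the positive direction. Let $\operatorname{pr}_g\colon T\to C_g=\R$ be the nearest-point projection, and define
\[
I_g(x,y)=\ell(g)\bigl(\operatorname{pr}_g(y)-\operatorname{pr}_g(x)\bigr).
\]
If $\ell(g)=0$, define $I_g=0$. The following properties are immediate:
\begin{gather}
I_g(x,y)+I_g(y,z)=I_g(x,z),\qquad I_g(x,g^jx)=j\,\ell(g)^2,\label{I1}\\
|I_g(x,y)|\le\ell(g)\,d(x,y),\qquad I_{hgh^{-1}}(hx,hy)=I_g(x,y).\label{I2}
\end{gather}
The bound in the next lemma does not depend on $d(x,y)$.

\begin{lemma}\label{pants}
Suppose that each of $a$, $b$ and $ab$ moves each of $x$ and $y$ by at most $\delta$. Then
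\[
\bigl|I_{ab}(x,y)-I_a(x,y)-I_b(x,y)\bigr|\le12\,\delta^2 .
\]
\end{lemma}

\begin{proof}
All three translation lengths are at most $\delta$. Put $l=d(x,y)$. If $l\le4\delta$, the claim follows from \eqref{I2}. So assume $l>4\delta$. Let $\sigma\colon[0,l]\to T$ parametrize $[x,y]$ by arc length, and put $J=(\delta,l-\delta)$.

Let $g\in\{a,b,ab\}$ and $r\in J$. The point $g\sigma(r)$ lies in
\[
[gx,gy]\subset[gx,x]\cup[x,y]\cup[y,gy],
\]
and its distances from $gx$ and $gy$ both exceed $\delta$. So it lies in $[x,y]$. Thus $g\sigma(r)=\sigma(\psi(r))$ for an isometric embedding $\psi\colon J\to[0,l]$. By convexity, $|\psi(r)-r|\le\delta$ on $J$. Since $J$ has length greater than $2\delta$, the map $\psi$ cannot be a reflection. Therefore
\[
g\sigma(r)=\sigma(r+\tau_g)\quad\text{for all } r\in J,\qquad\text{where } |\tau_g|\le\delta .
\]
Note that $l/2+\tau_g\in J$. Applying first $b$ and then $a$ to $\sigma(l/2)$ gives
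\[
\tau_{ab}=\tau_a+\tau_b .
\]

The displacement of $g$ is constant on $\sigma(J)$. By (T1), so is the distance to $C_g$. The distance to a subtree can be constant on a nondegenerate segment only if it is zero there. Hence $\sigma(J)\subset C_g$ and $\ell(g)=|\tau_g|$, and so
\[
I_g\bigl(\sigma(\delta),\sigma(l-\delta)\bigr)=\tau_g\,(l-2\delta).
\]
The middle segment therefore contributes zero to $I_{ab}-I_a-I_b$. By \eqref{I2}, each of the two end segments contributes at most $3\delta^2$ in absolute value.
\end{proof}

\section{The positivity inequality}

From now on $n\ge200000$.

\begin{proposition}\label{elliptic}
Let $\Gamma\le\Lambda$ have finite index, and let $G_\Gamma$ act on a tree $T$. Then the fibre of every tube has a fixed point in $T$. For every vertex $v$ of the tiling, the image of $\pi_1\Theta_v$ in $G_\Gamma$ has a fixed point in $T$.
\end{proposition}

\begin{proof}
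Let $A$ be the translation subgroup of $\Gamma$, and restrict the action to $G_A$. This subgroup contains $K$, so it contains all the elements in question. The group $A$ acts freely, with finitely many orbits, on the vertices of the tiling, on its edges, and on the tubes. Sums over $v$ or $W$ below run over $A$-orbits.

For a tube $W$, let $\ell_W$ be the translation length of its fibre. For a vertex $v$, let $m_v$ be the maximum of $\ell_W$ over the six tubes at $v$. These numbers are $A$-invariant. Each face has at most six corners, so
\begin{equation}\label{mv}
\sum_v m_v^2\le6\sum_W\ell_W^2 .
\end{equation}

\smallskip\noindent\emph{Step 1: an equivariant map.}
Let $Z\subset\wt M$ be the set of all lifts of vertices of the graphs $\Theta_v$. We claim that there is a $G_A$-equivariant map $u\colon Z\to T$ such that
\begin{equation}\label{short}
d\bigl(u(z),u(z')\bigr)\le4m_v
\end{equation}
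whenever $z$ and $z'$ are joined by a lift of an edge of $\Theta_v$.

Choose one $v$ in each $A$-orbit and a lift $\wt z_-$ of $z_-\in\Theta_v$. Identify each loop based at $z_-$ with the deck transformation taking $\wt z_-$ to the endpoint of its lift. Put
\[
a=e_1f_1,\qquad b=e_2f_2,\qquad t=e_1f_2 .
\]
These loops generate $\pi_1\Theta_v$. The six loops of Lemma~\ref{six} are
\[
a,\quad b,\quad ab,\quad t,\quad bt^{-1}a,\quad tbt^{-1}a .
\]
Up to conjugacy, these are the six elements of Lemma~\ref{vertex}. So there is an $x_v\in T$ with
\begin{equation}\label{xv}
|a|_{x_v}\le3m_v,\qquad |b|_{x_v}\le3m_v,\qquad |t|_{x_v}\le m_v .
\end{equation}

Let $\wt z_+$ be the endpoint of the lift of $e_1$ starting at $\wt z_-$. Set $u(\wt z_-)=u(\wt z_+)=x_v$. The chosen points represent the orbits of the free action of $G_A$ on $Z$, so $u$ extends equivariantly. The edges $e_1,f_1,f_2,e_2$ have lifts with respective endpoints
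\[
(\wt z_-,\wt z_+),\quad(\wt z_+,a\wt z_-),\quad(\wt z_+,t\wt z_-),\quad(\wt z_-,bt^{-1}\wt z_+).
\]
So \eqref{short} follows from \eqref{xv}.

\smallskip\noindent\emph{Step 2: one identity for each tube.}
Let $W$ be a tube over a face with $k$ sides. Lift the universal cover of $W$ to $\wt M$, and let $g\in K$ be the deck transformation given by its oriented fibre. By Lemma~\ref{loop}, the loop $s_W$ lifts to a path through points
\[
z_0,\ z_0',\ z_1,\ z_1',\ \dots,\ z_{k-1},\ z_{k-1}',\ z_k=g^{n_W}z_0
\]
of $Z$. Here $z_j$ is joined to $z_j'$ by a lifted branch edge, and $z_j'$ is joined to $z_{j+1}$ by a lifted vertical edge. By \eqref{I1},
\begin{equation}\label{tube}
n_W\,\ell_W^2=\sum_{j=0}^{k-1}I_g\bigl(u(z_j),u(z_j')\bigr)+\sum_{j=0}^{k-1}I_g\bigl(u(z_j'),u(z_{j+1})\bigr).
\end{equation}
Call the terms of the first sum \emph{side terms} and those of the second \emph{corner terms}. We add the identities \eqref{tube} over all $A$-orbits of tubes.

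\smallskip\noindent\emph{Step 3: the corner terms.}
Each orbit of vertices $v$ contributes six corner terms. By \eqref{I2} and \eqref{short}, each is at most $4m_v^2$ in absolute value. So the corner terms total at most $24\sum_vm_v^2$.

\smallskip\noindent\emph{Step 4: the side terms.}
Each orbit of edges $\varepsilon=[v,w]$ contributes three side terms. One comes from a hexagon tube and two come from triangle tubes. By the equivariance of $u$ and \eqref{I2}, we may compute all three on the same lifted branch edge. Let its endpoints be $z$ and $z'$, ordered counterclockwise with respect to the hexagon.

Lifting the two petals along this edge gives two deck transformations. By continuity, they are the same at $z$ as at $z'$. For this step, call them $a$ and $b$. By \eqref{petals}, the element $g$ is $a$ for one triangle tube and $b$ for the other. After interchanging the names if necessary, it is $ab$ for the hexagon tube.

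The counterclockwise boundaries of the triangle and the hexagon traverse $\varepsilon$ in opposite directions. So, with $x=u(z)$ and $y=u(z')$, the three side terms add up to
\begin{equation}\label{three}
I_{ab}(x,y)-I_a(x,y)-I_b(x,y).
\end{equation}
At an endpoint of $\varepsilon$, each petal consists of two vertical edges. By \eqref{short}, each of $a$, $b$ and $ab$ therefore moves $x$ and $y$ by at most $16\max(m_v,m_w)$. Lemma~\ref{pants} bounds the absolute value of \eqref{three} by $3072\,(m_v^2+m_w^2)$. Every vertex has valence four, so the side terms total at most $12288\sum_vm_v^2$.

\smallskip\noindent\emph{Step 5: conclusion.}
Combining Steps 2--4 with \eqref{mv} gives
\[
\frac n2\sum_W\ell_W^2\ \le\ \sum_Wn_W\ell_W^2\ \le\ 12312\sum_vm_v^2\ \le\ 73872\sum_W\ell_W^2 .
\]
Since $n/2\ge100000$, every $\ell_W$ is zero. Hence every $m_v$ is zero, and \eqref{xv} shows that the image of $\pi_1\Theta_v$ fixes $x_v$.
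\end{proof}

\section{Fixed points for the whole group}

\begin{proposition}\label{FA}
Let $\Gamma\le\Lambda$ have finite index and contain a nontrivial rotation. Then every action of $G_\Gamma$ on a tree has a fixed point. That is, $G_\Gamma$ has Serre's property FA.
\end{proposition}

\begin{proof}
Let $G=G_\Gamma$ act on $T$. Call a closed two-sided embedded surface $F\subset M_\Gamma$, possibly empty or disconnected, \emph{admissible} if:
\begin{enumerate}
\item[(i)] for each component $U$ of $M_\Gamma\setminus F$, the image of $\pi_1U$ in $G$ fixes a vertex of $T$;
\item[(ii)] for each component $F_0$ of $F$, the image of $\pi_1F_0$ in $\Gamma$ is finite.
\end{enumerate}
We first construct an admissible surface, and then compress it to a union of spheres.

\smallskip\noindent\emph{Step 1: labels over vertices.}
Cone each hexagon from its centre. This refines the tiling to a $\Gamma$-invariant triangulation $\mathcal T$ of $\C$. The group $\Gamma$ permutes the triangles of $\mathcal T$ freely.

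Let $v$ be a vertex of $\mathcal T$, and let $H\le G$ be the stabilizer of a component of $\wt q^{-1}(v)$. We claim that $H$ fixes a vertex of $T$.
\begin{itemize}
\item If $v$ is a vertex of the tiling, its stabilizer in $\Gamma$ is trivial. So $H$ is a conjugate of the image of $\pi_1\Theta_v$, and Proposition~\ref{elliptic} applies.
\item If $v$ is the centre of a hexagon, then $H$ contains, with index at most three, the cyclic group generated by a tube fibre. By Proposition~\ref{elliptic}, $H$ has a finite orbit in $T$, and hence a fixed point.
\end{itemize}
We can therefore label the components of $\wt q^{-1}(v)$, for all vertices $v$ of $\mathcal T$, by vertices of $T$ in a $G$-equivariant way.

\smallskip\noindent\emph{Step 2: labels over edges.}
Let $\varepsilon$ be an edge of $\mathcal T$. By \S\ref{s:fib}, $q^{-1}(\varepsilon)$ is the image of a product $\varepsilon\times P$, where $P$ is a circle or a figure eight. This product is embedded over the interior of $\varepsilon$. So each component of $\wt q^{-1}(\operatorname{int}\varepsilon)$ abuts exactly one labelled component over each endpoint of $\varepsilon$, and thus has two end labels.

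Since $P$ is connected, $K$ permutes the components of $\wt q^{-1}(\operatorname{int}\varepsilon)$ transitively. Hence the distance $w(\varepsilon)$ in $T$ between the two end labels depends only on $\varepsilon$. The function $w$ is $\Gamma$-invariant.

Mark $w(\varepsilon)$ points on $\varepsilon$, dividing it into $w(\varepsilon)+1$ equal intervals. In each component of $\wt q^{-1}(\operatorname{int}\varepsilon)$, label the parts over these intervals by the successive vertices of the geodesic in $T$ between the end labels.

\smallskip\noindent\emph{Step 3: labels over triangles.}
Let $\Delta$ be a closed triangle of $\mathcal T$. Restrict the tubes to $\Delta$ and lift them to $\wt M$. This gives maps $\Delta\times\R\to\wt M$, which we call \emph{columns}. They cover $\wt q^{-1}(\Delta)$.

The labels at the three corners of a column span a tripod in $T$, possibly degenerate. The lengths of its legs are integers determined by the three values of $w$ on the sides of $\Delta$. In particular, these lengths are the same for all columns over $\Delta$, even when there are two tubes over $\Delta$.

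At each corner of $\Delta$, draw as many parallel arcs cutting off that corner as the length of the corresponding leg. Take the arcs to be disjoint and smooth, and to meet the sides perpendicularly at the marked points. Make these choices $\Gamma$-equivariantly. For each column, the complementary regions in $\Delta$ correspond to the vertices of its tripod. Label the part of the column over each region by the corresponding vertex. This agrees with the labels from Steps 1 and 2.

The arcs form a smooth $\Gamma$-invariant 1-manifold $\wh C\subset\C$, which misses the vertices of $\mathcal T$ and is transverse to the lines. The labels define a locally constant $G$-equivariant map
\begin{equation}\label{label}
\wt M\setminus\wt q^{-1}(\wh C)\longrightarrow\{\text{vertices of }T\}.
\end{equation}

\smallskip\noindent\emph{Step 4: an admissible surface.}
The map $q$ is transverse to $\wh C$, because it is a submersion off $\wh L$ and $\wh C$ is transverse to the lines. So $F=q^{-1}(\wh C)/\Gamma$ is a closed two-sided embedded surface in $M_\Gamma$. It satisfies (i), because the stabilizer of a component of the domain of \eqref{label} fixes the label of that component.

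Each component of $F$ projects into one component of $\wh C/\Gamma$. The latter is a simple closed curve in $\C/\Gamma=S^2(3,3,3)$ missing the cone points. Any such curve bounds a disc containing at most one cone point. It therefore represents an element of finite order in $\Gamma=\pi_1^{\rm orb}(\C/\Gamma)$. This proves (ii).

\smallskip\noindent\emph{Step 5: compression.}
Among all admissible surfaces, choose $F$ to minimize the sum of the squares of the genera of its components. Suppose that some component $F_0$ has positive genus.

By (ii), a finite-index subgroup of $\pi_1F_0$ maps into $K$. This subgroup is the fundamental group of a closed surface of positive genus, so it is not free. But $K$ is free by Lemma~\ref{free}. Hence $\pi_1F_0\to G$ is not injective. By the loop theorem \cite[Chapters 4 and 6]{He}, there is an embedded disc that meets $F$ exactly in its boundary, which is an essential curve on $F$. Let $F'$ be the result of compressing $F$ along this disc.

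Each component of $F'$ is a connected subsurface of $F$ with discs attached, so $F'$ satisfies (ii). On the complement, the compression cuts one component along the disc and attaches a 2-handle to the region on the other side of $F$. Neither operation enlarges the image in $G$ of the fundamental group of a component. So $F'$ satisfies (i). The sum of the squares of the genera has decreased, which is a contradiction.

Thus $F$ is a union of spheres, possibly empty. The manifold $M_\Gamma$ is irreducible and is not $S^3$, so these spheres bound balls, any two of which are nested or disjoint. The component of $M_\Gamma\setminus F$ outside all the balls carries the whole group $G$. By (i), $G$ fixes a vertex of $T$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection*{Which covers are Haken}
Every $M_\Gamma$ is irreducible by Lemma~\ref{free}. The fundamental group of a closed Haken 3-manifold acts without a global fixed point on the tree dual to an incompressible surface; see \cite[\S1]{Sh}. So Proposition~\ref{FA} shows that $M_\Gamma$ is non-Haken whenever $\Gamma$ contains a nontrivial rotation.

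Otherwise $\Gamma\cong\Z^2$. Then $M_\Gamma$ is irreducible with positive first Betti number, so it is Haken \cite[Lemma 6.6]{He}.

\subsection*{Part (a)}
Let $M_k=M_{\Lambda_k}$. It is a non-Haken cover of $M$ of degree $k^2$. It is also a double cover of $\wh Y/\Lambda_k$ branched along $\wh L/\Lambda_k$.

The components of this link correspond to the $\Lambda_k$-orbits of lines. The rotations in $\Lambda_k$ permute the three directions cyclically. The elements preserving the horizontal direction are the translations by $k(1-\omega)E$, whose imaginary parts form the group $k\frac{\sqrt3}{2}\Z$. Consecutive horizontal lines are $\frac{\sqrt3}{2}$ apart, so there are exactly $k$ orbits. The covering involution of $M_k$ therefore fixes exactly $k$ circles.

The Smith--Floyd inequality \cite[Chapter III]{Br} states that a smooth involution of a closed manifold $X$ satisfies
\[
\dim H_*(\operatorname{Fix};\F_2)\le\dim H_*(X;\F_2).
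\]
With Poincar\'e duality this gives $2k\le2+2\dim H_1(M_k;\F_2)$. The other two inequalities in (a) hold for every closed 3-manifold.

\subsection*{Hyperbolicity}
By Perelman's geometrization theorem, a closed irreducible 3-manifold with no embedded incompressible torus is hyperbolic or Seifert fibred; see \cite[Chapter 1]{AFW}. This applies to $M=M_1$.

Suppose $M$ were Seifert fibred. Then so would be $M_5$. A non-Haken Seifert fibred space with infinite fundamental group fibres over $S^2$ with three exceptional fibres \cite[Chapter VI]{J}, so its fundamental group is generated by three elements. But $\operatorname{rank}\pi_1M_5\ge4$ by (a). Hence $M$ is hyperbolic.

\subsection*{Part (b)}
The commutator subgroup of $\Lambda_\alpha$ consists of the translations by $\alpha(1-\omega)^2E$. It is contained in $\Lambda_{\alpha(1-\omega)}$, which is therefore normal of index three in $\Lambda_\alpha$. Take $N_j=M_\Gamma$ with $\Gamma=\Lambda_{(1-\omega)^j}$. Each of these groups contains the rotation $z\mapsto\omega z$, so each $N_j$ is non-Haken.

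\subsection*{Part (c)}
The double cover of $R\times S^1$ branched along $L$ and determined by $\chi$ does not depend on $n$. Every $M(n)$ is a Dehn filling of this compact manifold. Dehn filling does not increase simplicial volume, which is proportional to volume for closed hyperbolic 3-manifolds \cite[Chapter 6]{Th}. So the volumes of the $M(n)$ are bounded.

The group $H_1(Y;\Z)$ is generated by $s_1,\dots,s_5,c$, with the relation $\sum s_i=0$ and the five relations \eqref{slopes}. Its order is
\[
27\Bigl(2n+3\cdot\frac n3\Bigr)=81n .
\]
The map $M(n)\to Y$ is surjective on fundamental groups, since a generic loop based at a branch point lifts to a loop. Also $H_1(M(n);\Z)$ is finite, because $M(n)$ is non-Haken. Its order is thus at least $81n$, so the $M(n)$ represent infinitely many homeomorphism types.

Finally, a commensurability class of closed hyperbolic 3-manifolds contains only finitely many manifolds below any given volume. For arithmetic classes this is a theorem of Borel \cite{Bo}. For non-arithmetic classes it follows from Margulis's theorem that all members of the class cover one orbifold; see \cite[Chapter 10]{MR}. So the $M(n)$ represent infinitely many commensurability classes. \qed

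\end{document}
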